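\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\reg}{{\rm reg}}

\begin{document}

\title[Dominability of abelian fibrations]{Dominability of abelian fibrations and elliptic Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove that every Calabi--Yau threefold with a genus one fibration is holomorphically dominable by $\CC^3$. More generally, an abelian fibration over a rationally connected manifold is dominable if it has no multiple fibres in codimension one. No section is assumed: the fibration is untwisted over a copy of $\CC^n$ that stays close to a rational curve in the base.
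\end{abstract}

\maketitle

\section{Introduction}
Consider a K3 surface with a genus one fibration $S\to\PP^1$. Buzzard and Lu \cite{BL} showed that $S$ is dominable, i.e.\ that there is a holomorphic map $\CC^2\to S$ which is somewhere of maximal rank. In terms of Kodaira's theory \cite{Kod} the reason is this. The surface $S$ is a Tate--\v{S}afarevi\v{c} twist of its Jacobian, and analytically the twist disappears over $\CC\subset\PP^1$. So there is a holomorphic section over $\CC$, and translating it along the fibres provides the second variable.

Over a base of dimension two or more the argument breaks down. There is now a topological obstruction to the existence of a section, and it survives on affine charts, see Example \ref{ex:bicubic}. To our knowledge, it has been open whether the theorem of Buzzard and Lu extends to Calabi--Yau threefolds.

\subsection{} Our main result is that it does.

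\begin{thm}\label{thm:CY3}
Let $X$ be a Calabi--Yau threefold that admits a genus one fibration. Then $X$ is dominable by $\CC^3$, and so is every projective threefold birational to $X$.
\end{thm}

The fibration need not be flat or have a section, and its base may be singular. The second assertion is not a formal consequence of the first. Indeed, in high dimension there are smooth birational models of abelian varieties that are not dominable \cite[App.\ A]{OkaLocus}.

\subsection{} The theorem is deduced from a statement about abelian fibrations $f\colon X\to B$ of any dimension. We write $B^\circ\subset B_\reg$ for the Zariski open set of points over which $f$ is somewhere submersive, and say that $f$ has \emph{no multiple fibres in codimension one} if $B\setminus B^\circ$ has codimension at least two.

\begin{thm}\label{thm:main}
Let $f\colon X\to B$ be an abelian fibration such that $B^\circ$ contains a very free rational curve. Then $X$ is dominable at every point of a dense Zariski open subset.

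In particular, this holds if $B$ is smooth and rationally connected and $f$ has no multiple fibres in codimension one.
\end{thm}

Some hypothesis on multiple fibres is needed already for surfaces \cite{BL}. For genus one fibrations of Calabi--Yau manifolds it is automatic, which leads to the following.

\begin{cor}\label{cor:CYn}
A Calabi--Yau manifold of any dimension with a genus one fibration over a smooth base is dominable.
\end{cor}

\subsection{} Let us place these results among the known ones. If $f$ has a section and $B$ is dominable, then $X$ is dominable by the translation argument above. Over a curve, more can be said. An, Du, Guo, Wang, and Xie \cite[\S 7]{ADGWX} establish the stronger Oka property for Calabi--Yau threefolds that are fibred over $\PP^1$ by abelian surfaces with a section. All K3 surfaces are now known to be Oka as well \cite{OA}. For rationally connected manifolds, dense entire curves were constructed by Campana and Winkelmann \cite{CW}. What is new here is the treatment of non-trivial torsors over a base of dimension at least two.

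We do not prove the Oka property. In dimension four and higher, we also do not know whether Corollary \ref{cor:CYn} holds for all singular bases.

\subsection{} The idea of the proof is to choose the map $\CC^n\to B$, $n=\dim B$, so that the obstruction is never seen. On a rational curve in $B$ the obstruction is a torsion class, which is killed by a cyclic cover of the curve. It then vanishes on a thin neighbourhood of the curve, too. The analytic input is Proposition \ref{prop:tube}: every neighbourhood of a very free rational curve, however thin, receives a dominant map from $\CC^n$. The point of that proposition is the control over the image, rather than the dominability of $B$.

The analytic part is carried out in Section \ref{sec:FB} and the topological part in Section \ref{sec:untwist}. In Section \ref{sec:CY} we find the rational curves needed for Calabi--Yau manifolds.

\medskip\noindent
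{\bf Conventions:} We work over $\CC$. A variety $X$ of dimension $N$ is \emph{dominable at} a smooth point $x$ if there is a holomorphic map $(\CC^N,0)\to(X,x)$ which is locally biholomorphic at $0$. It is \emph{dominable} if this holds for some $x$.

An \emph{abelian fibration} is a surjective morphism $f\colon X\to B$ with connected fibres, from a smooth projective variety to a normal projective variety of positive dimension, whose general fibre is isomorphic to an abelian variety. For relative dimension one we speak of a \emph{genus one fibration}. A \emph{Calabi--Yau manifold} is a simply connected smooth projective variety with $\omega_X\simeq\ko_X$ and $H^0(X,\Omega^p_X)=0$ for $0<p<\dim X$. A holomorphic map $\gamma\colon\PP^1\to Y$ to a manifold is \emph{very free} if $\gamma^\ast T_Y$ is ample. If $Y$ is algebraic, the deformations of such a curve cover a dense open subset, and the general one avoids any given subset of codimension two \cite[II.3]{KoRat}.

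\section{Fatou--Bieberbach domains near a rational curve}\label{sec:FB}
This section is independent of the rest of the paper and is devoted to the following result.

\begin{prop}\label{prop:tube}
Let $Y$ be a complex manifold of dimension $n$, let $\gamma\colon\PP^1\to Y$ be very free, and let $N\subset\PP^1\times Y$ be an open neighbourhood of the graph of $\gamma$. Then there is a holomorphic map $\varphi\colon\CC^n\to N$ whose projection to $Y$ sends $0$ to $\gamma(0)$ and is locally biholomorphic at $0$.
\end{prop}

We shall realise $\CC^n$ as a domain $\Omega\subset\CC^n$ on which the first coordinate $z$ bounds all the others, and then deform the degenerate map $\gamma\circ z\colon\Omega\to Y$. Points of $\CC^n$ are written as $x=(x_0,\ldots,x_{n-1})$ with $z=x_0$.

\subsection{A nested sequence of domains}
The deformation argument needs some room around $\Omega$. We use a shift-like automorphism in the sense of Bedford and Pambuccian \cite{BP}. The domains $W_k$ below are variants of the sublevel sets of its Green function, cf.\ Forn{\ae}ss \cite{For}.

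\begin{lem}\label{lem:domains}
There are pseudoconvex domains $W_0\supset W_1\supset\cdots$ in $\CC^n$ and a constant $C\geq2$ with the following properties.
\begin{enumerate}
\item[(i)] All $W_k$ contain a fixed domain $\Omega\ni0$ that is biholomorphic to $\CC^n$.
\item[(ii)] One has $\|x\|\leq C(1+|z|)$ on $W_0$.
\item[(iii)] For $x\in W_{k+1}$, the polydisc of radius $C^{-k-1}(1+|z|)^{-4}$ around $x$ is contained in $W_k$.
\end{enumerate}
\end{lem}

\begin{proof}
For $n=1$ take $W_k=\Omega=\CC$. For $n\geq2$ extend $x$ to an infinite sequence by
\begin{equation}\label{eqn:rec}
x_{i+n}=(x_i-x_{i+1}^2)/2 .
\end{equation}
The shift $h(x)=(x_1,\ldots,x_n)$ is a polynomial automorphism of $\CC^n$ with $h(0)=0$ and $(dh_0)^n=\frac12\,{\rm id}$. Its basin of attraction $\Omega=\{x\mid x_i\to0\}$ is biholomorphic to $\CC^n$, see \cite[Appendix]{RR}.

Put $\lambda=2^{1/(n-1)}$ and $\beta_i=3^{\lambda^i}$ for $i\in\ZZ$. This sequence is increasing, with $\beta_i>1$ and $\beta_{i+n-1}=\beta_i^2$. For $j,k\geq0$ let
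$$P_{j,k}=\{\,x\mid |x_i|<\beta_{i-k}\text{ for }j\leq i<j+n\,\}.$$
This is the preimage of a polydisc under $h^j$. On it, (\ref{eqn:rec}) gives $|x_{j+n}|<\beta_{j+1-k}^2=\beta_{j+n-k}$, so that $P_{j,k}\subset P_{j+1,k}$. Hence,
$$W_k:=\bigcup\nolimits_jP_{j,k}=\{\,x\mid |x_i|<\beta_{i-k}\text{ for all }i\gg0\,\}$$
is an increasing union of pseudoconvex domains and thus pseudoconvex. Clearly, $\Omega\subset W_{k+1}\subset W_k$, which proves (i).

For $x\in W_k$ let $i=i_k(x)$ be the largest index with $|x_i|\geq3\beta_{i-k}$, and set $i=-1$ if there is none. We claim that for $1\leq l\leq i$
\begin{equation}\label{eqn:growth}
|x_l|\geq3\quad\text{and}\quad |x_m|\leq|x_l|^2/3\leq|x_{l-1}|\quad\text{for }l\leq m<l+n.
\end{equation}
For $l=i$ and $m>i$ we have $|x_m|<3\beta_{i-k}^2\leq|x_i|^2/3$, and the case $m=i$ follows from $|x_i|\geq3$. For any $l$, the last inequality in (\ref{eqn:growth}) follows from the preceding one and $x_{l-1}=x_l^2+2x_{l+n-1}$. In turn, it implies the first two inequalities for $l-1$. So the claim holds by descending induction. In particular,
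\begin{equation}\label{eqn:roots}
|x_i|\leq|x_l|\leq 3\,(|z|/3)^{2^{-l}}\quad\text{for }0\leq l\leq i.
\end{equation}

Let $x\in W_0$. If $i_0(x)\geq1$, then (\ref{eqn:growth}) gives $|x_m|\leq|z|$ for $0<m<n$. Otherwise, $|x_m|<3\beta_{n-1}=27$ for these $m$. This proves (ii).

For (iii), fix $j_0\geq1$ such that $4\beta_{l-1}\leq\beta_l$ for all $l\geq j_0$. Let $x\in W_{k+1}$, $i=i_{k+1}(x)$, and $J=\max(i+1,k+j_0)$. For $l\geq J$ we have $|x_l|+1<4\beta_{l-k-1}\leq\beta_{l-k}$. Thus, a point $x'$ lies in $P_{J,k}$ as soon as $|x'_l-x_l|\leq1$ for all $l<J+n$. Put $\delta_l=\max_{m<l+n}|x'_m-x_m|$. As long as $\delta_l\leq1$, the recursion (\ref{eqn:rec}) yields $\delta_{l+1}\leq(1+|x_{l+1}|)\,\delta_l$. So $W_k$ contains the polydisc of radius $1/\Pi$ around $x$, where
$$\Pi=\prod\nolimits_{l=1}^J(1+|x_l|).$$
If $i<k+j_0$, then by (\ref{eqn:roots}) and the definition of $i$ the $l$-th factor is at most $4\beta_{j_0}(1+|z|)^{2^{-l}}$. Hence, $\Pi\leq(4\beta_{j_0})^{k+j_0}(1+|z|)$. If $i\geq k+j_0$, then $J=i+1$ and $|x_l|\geq3\beta_0=9$ for $l\leq i$, so that $1+|x_l|\leq(|x_l|/3)^3$. Moreover, $|x_{i+1}|\leq|z|$ by (\ref{eqn:growth}). Now (\ref{eqn:roots}) gives $\Pi\leq(1+|z|)^4$. In both cases (iii) holds for large $C$.
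\end{proof}

\subsection{A Cousin problem with bounds}
We cover $W_k$ by the two open sets
$$W_k^0=W_k\cap\{|z|<3+2^{-k}\}\quad\text{and}\quad W_k^\infty=W_k\cap\{|z|>2-2^{-k}\}$$
and denote their intersection by $W_k^{0\infty}$. By Lemma \ref{lem:domains} (ii), the $W_k^0$ are uniformly bounded. Let $H_k$ be the Hilbert space of square integrable holomorphic functions on $W_k^{0\infty}$, and set $d=5n+2$.

\begin{lem}\label{lem:cousin}
There is a constant $M$ such that for every $k$ one can write each $c\in H_k$ as $c=b-a$, where $a\in\ko(W_k^0)$ and $b\in\ko(W_k^\infty)$ depend linearly on $c$ and satisfy
$$a(0)=0,\qquad\|a\|_{L^2}\leq M\|c\|_{L^2},\qquad
\sup_{W_{k+1}^0}|a|+\sup_{W_{k+1}^\infty}|b/z^d|\leq M^{k+1}\|c\|_{L^2}.$$
\end{lem}

\begin{proof}
In this proof, implied constants do not depend on $k$. Fix a smooth function $\chi(z)$ equal to $1$ near $\{|z|\leq2\}$ and to $0$ near $\{|z|\geq3\}$. The form $c\,\bar\partial\chi$, extended by zero, is $\bar\partial$-closed on $W_k$. By H\"ormander's theorem \cite[Thm.\ 4.4.2]{Hor}, the equation $\bar\partial u=c\,\bar\partial\chi$ has a solution on $W_k$ with
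$$\int_{W_k}|u|^2(1+\|x\|^2)^{-2}\lesssim\|c\|_{L^2}^2.$$
We take the solution of minimal norm, which is linear in $c$. Then $a=(\chi-1)c-u$ and $b=\chi c-u$ are holomorphic and $c=b-a$. By Lemma \ref{lem:domains} (ii),
\begin{equation}\label{eqn:L2}
\|a\|_{L^2(W_k^0)}+\|b/z^{n+2}\|_{L^2(W_k^\infty)}\lesssim\|c\|_{L^2}.
\end{equation}
All $W_k^0$ contain a fixed ball around $0$, so $|a(0)|\lesssim\|c\|_{L^2}$. Also, $z^{-n-2}$ is square integrable on $W_0^\infty$, again by (ii). We can therefore subtract $a(0)$ from both $a$ and $b$ without affecting (\ref{eqn:L2}).

Since $C\geq2$, the polydisc of Lemma \ref{lem:domains} (iii) around a point of $W_{k+1}^0$ lies in $W_k^0$, and similarly for $W_{k+1}^\infty$. The mean value inequality on it bounds $|a|$ and $|b/z^{n+2}|$ at the centre by a multiple of $C^{n(k+1)}(1+|z|)^{4n}\|c\|_{L^2}$. This is the remaining estimate.
\end{proof}

\subsection{Gluing}
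The polynomial growth of $b$ will be absorbed by the positivity of $\gamma^\ast T_Y$. The passage from $W_k$ to $W_{k+1}$ is handled by Newton's method on shrinking domains, as in KAM theory and in Forstneri\v{c}'s gluing lemmas \cite{Fors}.

\medskip\noindent{\it Proof of Proposition \ref{prop:tube}.}
We may compose $\gamma$ with $z\mapsto z^m$ and replace $N$ by its preimage. So we can assume that $d\gamma_0=0$ and that $\gamma^\ast T_Y\simeq\bigoplus\ko(d_i)$ with all $d_i\geq d$.

Over a disc in $\PP^1$, a neighbourhood of the graph is fibrewise biholomorphic to a neighbourhood of the zero section in $\gamma^\ast T_Y$, see \cite[\S 3.3]{Fors}. This gives charts $\Phi_0(z,y)$ and $\Phi_\infty(z,y)$ of $N$ over $\{|z|<5\}$ and $\{1/2<|z|\leq\infty\}$. They are defined for $y$ in a ball in $\CC^n$, the graph is $\{y=0\}$, and they can be chosen to induce the standard trivialisations of $\bigoplus\ko(d_i)$. Thus, for $1\leq|z|\leq4$ and small $y$,
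$$\Phi_0(z,y)=\Phi_\infty\bigl(z,A(z)\Psi(z,y)\bigr),\qquad A(z)={\rm diag}(z^{-d_i}),$$
with $\Psi(z,y)=y+O(\|y\|^2)$. Fix $\eta>0$ such that all these maps are defined for $\|y\|\leq\eta$ and $\|\partial_y\Psi-{\rm id}\|\leq1/(2M)$ there.

For small $\tau>0$ we construct holomorphic maps $F_k\colon W_k^0\to\CC^n$ and $G_k\colon W_k^\infty\to\CC^n$, starting with $F_0(x)=G_0(x)=\tau x$. Let
$$c_k=\Psi(z,F_k)-G_k\quad\text{and}\quad\varepsilon_k=\sup\nolimits_{W_k^{0\infty}}\|c_k\|,$$
so that $\varepsilon_0=O(\tau^2)$. Assume $\|F_k\|\leq\eta$, and write $a(c)$, $b(c)$ for the maps of Lemma \ref{lem:cousin}, applied componentwise. Then
$$c\longmapsto c_k+\bigl(\partial_y\Psi(z,F_k)-{\rm id}\bigr)a(c)$$
is a contraction of $H_k^{\oplus n}$. Its fixed point $c$ satisfies $\|c\|_{L^2}\leq2\|c_k\|_{L^2}$, and $a=a(c)$, $b=b(c)$ solve the linearised equation
$$b-\partial_y\Psi(z,F_k)\,a=c_k .$$
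Put $F_{k+1}=F_k+a$ and $G_{k+1}=G_k+b$. Provided that $\|F_{k+1}\|\leq\eta$ on $W_{k+1}^0$, we get
$$c_{k+1}=\Psi(z,F_k+a)-\Psi(z,F_k)-\partial_y\Psi(z,F_k)\,a=O(\|a\|^2).$$
So there is a constant $K\geq1$, independent of $k$ and $\tau$, with
$$\sup_{W_{k+1}^0}\|a\|+\sup_{W_{k+1}^\infty}\|b/z^d\|\leq K^{k+1}\varepsilon_k\quad\text{and}\quad\varepsilon_{k+1}\leq K^{2k+3}\varepsilon_k^2 .$$
The numbers $\theta_k=K^{2k+5}\varepsilon_k$ satisfy $\theta_{k+1}\leq\theta_k^2$. Hence, for small $\tau$ the corrections add up to at most $2\theta_0=O(\tau^2)$. By induction, this also justifies the assumptions $\|F_k\|\leq\eta$.

It follows that $F_k$ converges to a holomorphic map $F$ on $\Omega\cap\{|z|<3\}$, and $G_k$ to a holomorphic map $G$ on $\Omega\cap\{|z|>2\}$. They satisfy $\Psi(z,F)=G$ on the overlap. Moreover, $F=\tau x+O(\tau^2)$ and, as $d_i\geq d$, we have $A(z)G=O(\tau)$ uniformly. Therefore, $\Phi_0(z,F)$ and $\Phi_\infty(z,A(z)G)$ glue to a holomorphic map $\Omega\to N$.

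Finally, $F(0)=0$, and $dF_0=\tau\,{\rm id}+O(\tau^2)$ is invertible. Since $d\gamma_0=0$, the projection to $Y$ is locally biholomorphic at $0$, with value $\gamma(0)$. It remains to identify $(\Omega,0)$ with $(\CC^n,0)$.\qed

\section{Untwisting near a rational curve}\label{sec:untwist}
Throughout this section, $f\colon X\to B$ is an abelian fibration of relative dimension $g$ over a base of dimension $n$. By a \emph{lift} of a map $u$ to $B$ we mean a map $s$ to $X$ with $f\circ s=u$.

\subsection{Translations}\label{sec:transl}
Choose an effective ample divisor $D\subset B$ such that $U=B\setminus D$ is smooth, $f$ is smooth over $U$ with abelian varieties as fibres, and the relative tangent bundle over $U$ is trivialised by vector fields $v_1,\ldots,v_g$. For $k\gg0$, the $v_i$ extend to sections of $T_X\otimes f^\ast\ko(kD)$. In this way, local sections of
$$E:=\ko_B(-kD)^{\oplus g}$$
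define holomorphic vector fields on $X$. By continuity they are vertical and commute, and they are complete because $f$ is proper. Their flows at time one define a holomorphic fibrewise action
$$E\times_BX\to X,\qquad(e,x)\mapsto x+e.$$
For $b\in U$ and $x\in X_b$, the orbit map $E_b\to X_b$ is the universal cover. We will not need to know anything about the action over $D$.

\begin{remark}
Regluing a fibration by a cocycle of vertical vector fields goes back to Kodaira \cite{Kod}. For Lagrangian fibrations, see Markman \cite[\S 7]{Mark} and Abasheva--Rogov \cite{AR}. The twists obtained in this way form the identity component of the analytic Tate--\v{S}afarevi\v{c} group. In this language, the next two lemmas say that $X$ lies in the identity component near a suitable rational curve.
\end{remark}

\subsection{The topological obstruction}
Let us first see why one cannot simply use an affine chart of the base.

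\begin{ex}\label{ex:bicubic}
Let $X\subset\PP^2\times\PP^2$ be a smooth hypersurface of bidegree $(3,3)$, fibred by the first projection, and let $\ell\subset\PP^2$ be a general line. A holomorphic section over $\PP^2\setminus\ell\simeq\CC^2$ would define a class in $H^2(X\setminus X_\ell,\ZZ)$ of degree one on the fibres. As $H^1(X_\ell,\ZZ)=0$, this class would extend to $X$. But by the Lefschetz theorem, all classes in $H^2(X,\ZZ)$ have fibre degree divisible by three.
\end{ex}

Consider now a morphism $\gamma\colon\PP^1\to B^\circ$ with $\gamma(0),\gamma(\infty)\in U$. We call a continuous lift of $\gamma$ \emph{admissible} if near each of the finitely many points of $\gamma^{-1}(D)$ it is the composition of $\gamma$ with a local holomorphic section of $f$.

\begin{lem}\label{lem:top}
For some $m\geq1$, the composition of $\gamma$ with $\nu(z)=z^m$ has an admissible lift.
\end{lem}

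\begin{proof}
Choose small disjoint discs around the points of $\gamma^{-1}(D)$, avoiding $0$ and $\infty$. Since $\gamma$ maps to $B^\circ$, we can lift $\gamma$ on their closures by means of local holomorphic sections of $f$. Let $R\subset\PP^1$ be the complement of the open discs. Over $R$, the pull-back of $X$ is a bundle of tori, and we denote by $\Lambda$ the local system of their first integral homology groups. The only obstruction to extending the given lift from $\partial R$ to $R$ is a class
$$c\in H^2(R,\partial R;\Lambda)\simeq H_0(R,\Lambda)=(\Lambda_0)_{\pi_1(R,0)}.$$
Concretely, the lift extends to the complement of a small disc around $0$. Its restriction to the boundary of that disc defines an element $\lambda\in\Lambda_0$, which represents $c$ up to sign.

We claim that $c$ is torsion. Let $Z\to\PP^1$ be a resolution of the main component of $X\times_B\PP^1$ that is an isomorphism over $\gamma^{-1}(U)$. The holomorphic lifts over the discs factor through $Z$. So the loop $\lambda$ bounds a disc in $Z$. By the global invariant cycle theorem \cite[Thm.\ 4.1.1]{Del}, the group $H^1(Z,\QQ)$ surjects onto the monodromy invariants in $H^1(Z_0,\QQ)$. Dually, $H_0(R,\Lambda)\otimes\QQ$ injects into $H_1(Z,\QQ)$, and the claim follows.

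Choose $m$ with $mc=0$ and let $R'=\nu^{-1}(R)$. The obstruction for $\gamma\circ\nu$ is $\nu^\ast c$. By the projection formula, its image under
$$\nu_\ast\colon H_0(R',\nu^\ast\Lambda)\to H_0(R,\Lambda)$$
is $mc=0$. Since $\nu^{-1}(0)=\{0\}$, every loop in $R$ based at $0$ lifts to a loop in $R'$. So $\pi_1(R',0)\to\pi_1(R,0)$ is surjective and $\nu_\ast$ is an isomorphism. Hence, $\nu^\ast c=0$.
\end{proof}

\subsection{From continuous to holomorphic lifts}
Denote by $u\colon\PP^1\times B^\circ\to B$ the projection and by $\Gamma\subset\PP^1\times B^\circ$ the graph of $\gamma$.

\begin{lem}\label{lem:cocycle}
Assume that $\gamma$ has an admissible lift. Then there are open sets $V_i\subset\PP^1\times B^\circ$ covering $\Gamma$, holomorphic lifts $s_i\colon V_i\to X$ of $u$, and a holomorphic cocycle $(e_{ij})$ with values in $u^\ast E$ such that $s_i=s_j+e_{ij}$ on $V_i\cap V_j$.
\end{lem}

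\begin{proof}
View the admissible lift as a map $s\colon\Gamma\to X$. Near each $p\in\Gamma$ there are a holomorphic lift $s_p$ of $u$ and a continuous section $t_p$ of $u^\ast E|_\Gamma$ with $s=s_p+t_p$ on $\Gamma$. If $u(p)\in D$, this holds with $t_p=0$ by admissibility. If $u(p)\in U$, take any $s_p$ with $s_p(p)=s(p)$ and use that the orbit maps are locally biholomorphic.

Cover $\Gamma$ by finitely many compact sets $K_i$, near each of which such data $(s_i,t_i)$ exist, and such that every point over $D$ lies in only one $K_i$. For $i\neq j$, the set $K_i\cap K_j$ lies over $U$. Near it, the solutions $e$ of $s_i=s_j+e$ form a submanifold of the total space of $u^\ast E$ that is locally biholomorphic to the base. The difference $t_j-t_i$ is a continuous section of this submanifold over $K_i\cap K_j$. It therefore extends to a holomorphic section $e_{ij}$ on a neighbourhood, and the extension is unique as a germ.

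Set $e_{ii}=0$. The relation $e_{ij}+e_{jk}=e_{ik}$ holds on $K_i\cap K_j\cap K_k$ and so, by uniqueness, on a neighbourhood. It now suffices to take small enough open sets $V_i\supset K_i$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}
The points of $U$ that lie on a very free curve in $B^\circ$ contain a dense Zariski open set. Let $b$ be such a point and choose $\gamma\colon\PP^1\to B^\circ$ very free with $\gamma(0)=b$ and $\gamma(\infty)\in U$. By Lemma \ref{lem:top}, we may assume that $\gamma$ has an admissible lift. Let $V_i$, $s_i$, and $e_{ij}$ be as in Lemma \ref{lem:cocycle}.

Proposition \ref{prop:tube} provides a holomorphic map $\varphi\colon\CC^n\to\bigcup V_i$ such that $\psi=u\circ\varphi$ is locally biholomorphic at $0$ and $\psi(0)=b$. The bundle $\psi^\ast E$ is a sum of line bundles on $\CC^n$. So it is trivial and $H^1(\CC^n,\psi^\ast E)=0$. Write $\varphi^\ast e_{ij}=e_i-e_j$. Then the maps $s_i\circ\varphi-e_i$ glue to a holomorphic lift $\sigma\colon\CC^n\to X$ of $\psi$, and we obtain a holomorphic map
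$$\CC^n\times\CC^g\simeq\psi^\ast E\to X,\qquad(\zeta,e)\mapsto\sigma(\zeta)+e.$$
It is locally biholomorphic at every point of $\{0\}\times\CC^g$, and it maps this subspace onto $X_b$. So $X$ is dominable at all points of $X_b$.

For the last assertion, recall that a smooth projective rationally connected variety contains a very free curve, which can be moved off $B\setminus B^\circ$ if this set has codimension at least two.\qed

\section{Calabi--Yau manifolds}\label{sec:CY}
It remains to check the hypothesis of Theorem \ref{thm:main}. This is quick when the base is smooth. A singular base requires more care, for a resolution of it may carry multiple fibres over the exceptional curves.

\subsection{Multiple fibres}
We begin with two well-known observations. See \cite{KOS} for a study of multiple fibres of more general Calabi--Yau fibrations.

\begin{remark}\label{rem:bir}
A prime divisor $P\subset B$ meets $B^\circ$ if and only if the generic fibre of $f$ has a point over the fraction field of the strict henselisation of $\ko_{B,P}$. Indeed, by properness such a point spreads out to an \'etale local section near the general point of $P$, and $f$ is submersive along a section. So, for fixed $B$, having no multiple fibres in codimension one is a property of the generic fibre alone.
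\end{remark}

\begin{lem}\label{lem:mult}
A genus one fibration $f\colon X\to B$ with $\omega_X\simeq\ko_X$ has no multiple fibres in codimension one.
\end{lem}

\begin{proof}
Let $C\subset B_\reg$ be a general complete intersection curve of very ample divisors. Then $f$ is transversal to $C$, and by adjunction the canonical bundle of the smooth surface $X_C$ is pulled back from $C$. So $X_C\to C$ is relatively minimal and, by Kodaira's canonical bundle formula, has no multiple fibres. By Kodaira's classification, each fibre then has a reduced component. At a general point of it, $X_C\to C$ is submersive, and by transversality so is $f$. Hence, $C\subset B^\circ$ and $B\setminus B^\circ$ contains no divisor.
\end{proof}

\noindent{\it Proof of Corollary \ref{cor:CYn}.}
By Koll\'ar and Larsen \cite[Thm.\ 14]{KL}, a dominant rational map from a simply connected projective manifold with trivial canonical bundle to a non-uniruled variety is the projection to a direct factor followed by a generically finite map. A Calabi--Yau manifold in our sense is not a product. So the maximal rationally connected quotient of the base is a point. Now apply Lemma \ref{lem:mult} and Theorem \ref{thm:main}.\qed

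\subsection{The base of an elliptic Calabi--Yau threefold}
The next result is essentially due to Nakayama \cite[App.\ A]{Nak} and Gross \cite{Gross}. We give a proof in the form that we need, using the minimal model program for threefolds \cite{KoMo}.

\begin{prop}\label{prop:base}
Let $f\colon X\to B$ be a genus one fibration of a Calabi--Yau threefold. Then $X$ is birational to a Calabi--Yau threefold $X'$ with an equidimensional genus one fibration $f'\colon X'\to T$. The surface $T$ is rational with at most Du Val singularities, and $T_\reg$ is simply connected.
\end{prop}

\begin{proof}
Assume that a divisor is contracted to a point $b\in B$. Pull back the hyperplane sections through $b$, and write the resulting linear system as $|L|+F$ with $|L|$ mobile and $F\neq0$ supported over $b$. Run the minimal model program for $(X,\epsilon L)$ over $B$. As $|L|$ is mobile, all steps are flops, and these preserve smoothness \cite[Thm.\ 2.4]{KoFlops}. By log abundance \cite{KMM}, the divisor $L$ is semiample over $B$ on the resulting threefold $X_1$.

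This defines a factorisation $X_1\to B_1\to B$ in which the second map is birational. It is not an isomorphism. Otherwise, a multiple of $F$ would be cut out by a section of a line bundle on $B$ vanishing only at $b$. So $\rho(B)<\rho(B_1)\leq\rho(X)$, and after finitely many repetitions we reach an equidimensional fibration $f'\colon X'\to T$.

The open set $f'^{-1}(T_\reg)$ has a complement of codimension at least two, so it is simply connected. Since the fibres are connected, $T_\reg$ is simply connected, too. Thus, a resolution of $T$ is simply connected. It has $p_g=0$, because $X'$ has no two-forms, and $\kappa\leq0$ by \cite{Vie}. By the classification of surfaces, it is rational.

Next, let $t\in T$. A general smooth surface germ through a point of $f'^{-1}(t)$ is finite over $(T,t)$, so $t$ is a quotient singularity. \'Etale locally we write $T=V/G$ with $V$ smooth, where $G$ fixes a point $0$ and acts freely elsewhere. Let $Y$ be the normalisation of $X'\times_TV$. The map $Y\to X'$ is \'etale away from the fibre over $t$. As this fibre has codimension two, the map is \'etale everywhere by purity. So $Y$ is smooth, $G$ acts freely on it, and $\omega_Y\simeq\ko_Y$ equivariantly.

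The morphism $q\colon Y\to V$ is equidimensional and hence flat. By \cite[Prop.\ 7.6]{KoHDI}, the trace map gives an equivariant isomorphism $R^1q_\ast\ko_Y\simeq R^1q_\ast\omega_Y\simeq\omega_V$. As $q_\ast\ko_Y=\ko_V$ is locally free as well, base change shows that the fibre $Y_0$ satisfies
$$H^0(Y_0,\ko)=\CC\quad\text{and}\quad H^1(Y_0,\ko)\simeq\omega_V\otimes k(0).$$
The action on $Y_0$ is free, so $\chi(Y_0/G,\ko)=\chi(Y_0,\ko)/|G|=0$. Therefore, $G$ acts trivially on $H^1(Y_0,\ko)$. In other words, $G\subset{\rm SL}(T_0V)$ and $t$ is a Du Val singularity.
\end{proof}

\subsection{Very free curves in the base}
We use the theorem of Keel and McKernan that the smooth locus of a projective surface with quotient singularities and ample anticanonical class is rationally connected \cite[Cor.\ 1.6]{KM}. In particular, it contains a very free curve.

\begin{lem}\label{lem:free}
Let $T$ be a projective rational surface with Du Val singularities such that $T_\reg$ is simply connected. Then $T_\reg$ contains a very free rational curve.
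\end{lem}

\begin{proof}
The minimal model program gives a birational morphism $T\to S$ to a Mori fibre space. Each step contracts a curve to a smooth point, because all discrepancies over that point become positive. So $S$ has Du Val singularities, and $T_\reg$ maps birationally to $S_\reg$, which is therefore simply connected. As $T\to S$ is an isomorphism over the complement of a finite set, it suffices to find a very free curve in $S_\reg$. If $-K_S$ is ample, this is the result just quoted.

Otherwise, there is a fibration $S\to\PP^1$ with irreducible fibres and general fibre $\PP^1$. At most two fibres are multiple. Indeed, three of them would allow a non-trivial cover of $\PP^1$ with ramification indices dividing their multiplicities, and its normalised pull-back would be a connected \'etale cover of $S_\reg$. Hence, after a cyclic base change $\PP^1\to\PP^1$ and normalisation, we obtain a finite cover $S'\to S$ such that all fibres of $S'\to\PP^1$ are generically reduced.

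Resolve $S'$ and mark in each reducible fibre one component that is not exceptional over $S'$. It has multiplicity one. Since the canonical class has degree $-2$ on the fibre, there is a $(-1)$-curve other than the marked component. Contracting such curves repeatedly, we arrive at a Hirzebruch surface $\Sigma$ and a dominant rational map $\Sigma\dashrightarrow S$ that contracts no curve. Away from a finite set, this is a morphism to $S_\reg$. It sends a general very free curve in $\Sigma$ to a very free curve in $S_\reg$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:CY3}.}
Let $Y$ be any projective threefold birational to $X$, and let $X'\to T$ be as in Proposition \ref{prop:base}. Choose a smooth projective $\tilde X$ with birational morphisms to $Y$ and to $X'$. Then $\tilde X\to T$ is a genus one fibration with the same generic fibre as $X'\to T$. By Lemma \ref{lem:mult} and Remark \ref{rem:bir}, the associated open set $T^\circ$ has finite complement. By Lemma \ref{lem:free}, it contains a very free curve. So $\tilde X$ is dominable by Theorem \ref{thm:main}, and hence so is $Y$.\qed

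\begin{remark}
(i) A Calabi--Yau threefold fibred over $\PP^1$ by abelian surfaces is dominable, too, with or without a section. As in the proof of Lemma \ref{lem:free}, at most two fibres are non-trivial multiples of a divisor. At all other points there are local sections, since a torsor under an abelian variety with points of coprime degrees is trivial. A cyclic base change removes the multiple fibres, and Theorem \ref{thm:main} applies to a resolution of the pull-back.

(ii) Every smooth projective threefold with numerically trivial canonical class and a genus one fibration is dominable. Indeed, by the Beauville--Bogomolov decomposition it has an \'etale cover which is an abelian threefold, the product of a K3 surface and an elliptic curve, or a Calabi--Yau threefold with a genus one fibration. The first case is clear, the second follows from \cite{OA}, and the third is Theorem \ref{thm:CY3}.
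\end{remark}

\end{document}
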